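\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\DeclareMathOperator{\cov}{cov}
\def\one{\mathbf 1}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Lam{\Lambda}
\def\vt{\vartheta}

\begin{document}

\title{The third power moment of Hardy's function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent Hardy's function
$$
Z(t)=\chi(\tfrac12+it)^{-1/2}\zeta(\tfrac12+it),\qquad\text{where } \zeta(s)=\chi(s)\zeta(1-s),
$$
is real for real $t$ and has the same absolute value as $\zeta(\tfrac12+it)$. Its even moments are thus the usual moments of the zeta-function, while its odd moments measure how nearly its positive and negative values cancel. Cancellation in the first moment gives the classical proof that infinitely many zeros lie on the critical line, and the true size of that moment is now known. Ivi\'c \cite{Iv1} showed that $\int_0^T Z(t)\,dt\ll T^{1/4+\epsilon}$, and Korolev \cite{Ko} and Jutila \cite{Ju} showed that this integral is both $O(T^{1/4})$ and $\Omega_\pm(T^{1/4})$.

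The third moment has proved much harder. If signs are ignored then
$$
\int_0^T|Z(t)|^3\,dt\asymp T(\log T)^{9/4},
$$
the lower bound being due to Ramachandra \cite{Ra} and the upper bound to Bettin, Chandee and Radziwi\l\l\ \cite{BCR}. In 2003 Ivi\'c asked whether the signs save any fixed power of $T$ (see \cite[Problem 3]{Iv3}). This was answered in the recent preprint \cite{Cu}, which is the work closest to ours and which obtains
\begin{equation}\label{eq:earlier}
\int_0^T Z(t)^3\,dt\ll T^{1-1/800}.
\end{equation}
Far more cancellation is expected. Ivi\'c \cite{Iv3} predicted that the integral is $\Omega_\pm(T^{3/4})$, and that this is essentially its full size.

\begin{conjecture}
For every $\epsilon>0$ we have $\int_0^T Z(t)^3\,dt\ll T^{3/4+\epsilon}$.
\end{conjecture}

In this paper we obtain two thirds of the conjectured saving. Our main theorem, stated in the next section, concerns an exponential sum. It has the following unconditional consequence.

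\begin{corollary}
For $T\ge 1$ and every $\epsilon>0$ we have
$$
\int_0^T Z(t)^3\,dt\ll_\epsilon T^{5/6+\epsilon}.
$$
\end{corollary}

Thus the saving $1/800$ in \eqref{eq:earlier} is raised to $1/6$. We do not reach the saving $1/4$ of Conjecture 1, which remains open. Corollary 1 may also be written as
$$
\int_{\substack{0\le t\le T\\ \pm Z(t)>0}}|\zeta(\tfrac12+it)|^3\,dt=\frac12\int_0^T|\zeta(\tfrac12+it)|^3\,dt+O(T^{5/6+\epsilon}),
$$
for either choice of sign. By partial integration, it shows that the Mellin transform $\int_1^\infty Z(t)^3t^{-s}dt$, studied in \cite{Iv2}, is holomorphic for $\mathrm{Re}(s)>5/6$.

The third moment is governed by a sum over three integer variables, typically of size $N\asymp T^{1/2}$, with phase $\frac32(x_1x_2x_3)^{2/3}$. It is a familiar step, as in the work of Bombieri and Iwaniec \cite{BI}, to cut an exponential sum into pieces on which the phase is close to a polynomial of low degree. Here the natural pieces would be cubes of side $N^{1/3}$, on which the phase is essentially quadratic. But square-root cancellation in every cube would only give the bound $T$ for the moment. Our starting point is that the phase is homogeneous of degree two, so that its Hessian is constant along rays. It is therefore essentially quadratic on much larger sets, namely tubes of length $N$ and width $N^{1/3}$ pointing at the origin. We prove that the sums over these tubes have square-root cancellation on average over the direction of the tube.

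The sum over a tube is a theta sum in three variables, and its square is bounded in terms of the number of short vectors in a symplectic lattice of rank six. Bounds of this kind are well known; see Buterus, G\"otze, Hille and Margulis \cite{BGHM} and Marklof and Welsh \cite{MW}. To average them we adapt the system of inequalities for covolumes of sublattices introduced by Eskin, Margulis and Mozes \cite{EMM}, and used together with theta sums in \cite{BGHM}. In a related spirit, Beresnevich and Yang \cite{BY} use the non-divergence of lattices to count rational points near curved manifolds. We prove everything that we need about lattices from basic reduction theory. No use is made of cancellation between different tubes, and this is where further progress on Conjecture 1 would have to come from.

\section{The exponential sum with $d_3(n)$}

\noindent Let $d_3(n)$ be the number of ways of writing $n$ as an ordered product of three positive integers, and put $e(x)=e^{2\pi ix}$. Ivi\'c \cite{Iv2} (see also \cite[(4.2)]{Iv3}) proved that
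\begin{equation}\label{eq:ivic}
\int_T^{2T}Z(t)^3dt=2\pi\sqrt{\frac23}\sum_{(\frac T{2\pi})^{3/2}\le n\le(\frac T\pi)^{3/2}}\frac{d_3(n)}{n^{1/6}}\cos\Big(3\pi n^{2/3}+\frac\pi8\Big)+O(T^{3/4+\epsilon}).
\end{equation}
Accordingly, Conjecture 1 would follow from his stronger conjecture (see \cite{Iv4}) on the sum
$$
S(X)=\sum_{n\le X}d_3(n)\,e(\tfrac32n^{2/3}).
$$

\begin{conjecture}
For every $\epsilon>0$ we have $S(X)\ll X^{2/3+\epsilon}$.
\end{conjecture}

Mean value theorems for the zeta-function give $S(X)\ll X^{5/6+\epsilon}$, which corresponds to no saving in the third moment. Our main result is the following.

\begin{theorem}
For $X\ge1$ and every $\epsilon>0$ we have
$$
S(X)\ll_\epsilon X^{13/18+\epsilon}.
$$
\end{theorem}

By Theorem 1 and partial summation, the sum in \eqref{eq:ivic} is $\ll (T^{3/2})^{13/18-1/6}T^\epsilon=T^{5/6+\epsilon}$. Adding over dyadic intervals gives Corollary 1. The rest of the paper proves Theorem 1. Implied constants may depend on $\epsilon$, whose value may change from line to line.

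\section{A family of lattices}

\noindent By a lattice we mean a discrete subgroup of a Euclidean space of dimension at most six. We write $\cov(\Lam)$ for the covolume of $\Lam$ in its span, with $\cov(\{0\})=1$, and $\Lam^*$ for the dual lattice in that span. A sublattice $L\subset\Lam$ is primitive if it is the intersection of $\Lam$ with a subspace. In that case we identify $\Lam/L$ with the projection of $\Lam$ orthogonal to $L$. Put
$$
\vt(\Lam)=\sum_{v\in\Lam}e^{-\pi|v|^2}.
$$
We first collect some standard facts.

\begin{lemma}\label{lem:basic}
Let $\Lam$ be a lattice. For any fixed $c>0$ we have
\begin{equation}\label{eq:equiv}
\vt(\Lam)\asymp\#\{v\in\Lam:|v|\le c\}\asymp\sum_{v\in\Lam}(1+|v|)^{-7}\asymp\max_L\cov(L)^{-1},
\end{equation}
where the maximum is over all primitive sublattices. If $L$ and $L'$ are primitive, then
\begin{equation}\label{eq:poisson}
\vt(\Lam)\le\vt(L)\vt(\Lam/L),\qquad \vt(L^*)=\cov(L)\vt(L),
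\end{equation}
and
\begin{equation}\label{eq:submod}
\cov(L\cap L')\cov(L+L')\le\cov(L)\cov(L').
\end{equation}
\end{lemma}

\begin{proof}
By reduction theory $\Lam$ has a basis $b_j$ with $|\sum x_jb_j|\asymp\max|x_j||b_j|$ for all real $x_j$. In this basis each quantity in \eqref{eq:equiv} is seen to have order $\prod_j\max(1,|b_j|^{-1})$. For the last of them, note that $\cov(L)$ is the length of the wedge product of a basis of $L$, which is a non-zero integer combination of wedge products of the $b_j$.

Poisson summation gives the identity in \eqref{eq:poisson}. It also shows that the Gaussian sum over any translate of $L$ within its span is at most $\vt(L)$. Splitting $\Lam$ into cosets of $L$ then gives the inequality in \eqref{eq:poisson}. Finally, $(L+L')/L'$ is an orthogonal projection of $L/(L\cap L')$ and has the same rank, so its covolume is no larger. This is \eqref{eq:submod}.
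\end{proof}

Let $\one=(1,1,1)$, and let $\Pi\subset\R^3$ be the plane orthogonal to $\one$. Let $P$ and $Q$ be the orthogonal projections onto $\R\one$ and $\Pi$. We write the vectors of $V=\R^3\times\R^3$ as $(p,m)$, and split $V$ into the orthogonal subspaces
$$
V_{-3}=\R\one\times\{0\},\quad V_{-1}=\{0\}\times\Pi,\quad V_1=\Pi\times\{0\},\quad V_3=\{0\}\times\R\one.
$$
We say that $V_j$ has weight $j$. For $w\ge1$ let $a_w$ be the map which multiplies $V_j$ by $w^j$, so that
\begin{equation}\label{eq:norm}
|a_w(p,m)|\asymp w^{-3}|Pp|+w^{-1}|Qm|+w|Qp|+w^3|Pm|.
\end{equation}
Given $u\in\Pi$, we attach to $h,k\in\Z^3$ the vector $(p,m)$ with coordinates
\begin{equation}\label{eq:pm}
p_i=\frac{h_ie^{-u_i}+k_ie^{u_i}}{\sqrt2},\qquad m_i=\frac{h_ie^{-u_i}-k_ie^{u_i}}{\sqrt2}.
\end{equation}
Let $\Lam(u,w)$ be the lattice formed by the vectors $a_w(p,m)$ as $h$ and $k$ vary. We refer to $(h,k)$ as the coordinates of such a vector.

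The form $\omega((p,m),(p',m'))=m\cdot p'-p\cdot m'$ is preserved by $a_w$, and on $\Lam(u,w)$ it equals $h\cdot k'-k\cdot h'$.

\begin{lemma}\label{lem:sympl}
Let $L$ be a primitive sublattice of $\Lam=\Lam(u,w)$ on which $\omega$ vanishes, and put $L^\omega=\{v\in\Lam:\omega(v,L)=0\}$. Then
$$
\vt(\Lam)\le\cov(L)\,\vt(L)^2\,\vt(L^\omega/L).
$$
\end{lemma}

\begin{proof}
Since $\omega$ is unimodular on $\Lam$ and $L$ is primitive, the map $v\mapsto\omega(v,\cdot)$ is a bijection from $\Lam/L^\omega$ to $L^*$. It is an isometry, because $\omega$ is represented by an orthogonal matrix. Now apply \eqref{eq:poisson} to the chain $L\subset L^\omega\subset\Lam$.
\end{proof}

\section{First reductions for Theorem 1}

\noindent For $x\in\R_{>0}^3$ put
$$
\lambda(x)=(x_1x_2x_3)^{1/3},\qquad f(x)=\tfrac32\lambda(x)^2,\qquad \ell(x)=\Big(\log\frac{x_i}{\lambda(x)}\Big)_{1\le i\le3}\in\Pi.
$$
Thus $\ell(x)$ records the direction of $x$. From now on $N$ is large, $N<N_1\le2^{1/3}N$, and
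$$
W=N^{1/3}.
$$
The sum to be estimated is
$$
\mathcal S(N,N_1)=S(N_1^3)-S(N^3)=\sum_{\substack{x\in\mathbb N^3\\ N<\lambda(x)\le N_1}}e(f(x)).
$$

Fix a smooth function $\psi\ge0$ on $\Pi$, supported in the unit disc and with integral $1$. For every $x$ we have
\begin{equation}\label{eq:unity}
W^4\int_\Pi\psi\big(W^2(\ell(x)-u)\big)\,du=1.
\end{equation}
Hence $\mathcal S(N,N_1)=W^4\int_\Pi\mathcal T(u)\,du$, where
$$
\mathcal T(u)=\sum_{\substack{x\in\mathbb N^3\\ N<\lambda(x)\le N_1}}\psi\big(W^2(\ell(x)-u)\big)e(f(x))
$$
is the sum over the tube with direction $u$. Consider the hexagon
$$
\mathcal H=\{u\in\Pi:\ \max_iu_i-\min_iu_i\le\log N\}.
$$
We write $\mathcal B(N,N_1)$ for the contribution of $u\in\mathcal H$, where the three variables are relatively balanced, and $\mathcal U(N,N_1)$ for the contribution of the remaining, unbalanced, directions. Then
\begin{equation}\label{eq:split}
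\mathcal S(N,N_1)=\mathcal U(N,N_1)+\mathcal B(N,N_1).
\end{equation}
We begin with the unbalanced part, for which we obtain the bound predicted by Conjecture 2.

\section{Estimating $\mathcal U(N,N_1)$: Passing to Gauss sums}

\noindent We use van der Corput's transformation in the following form \cite[Lemma 3.6]{GK}. Let $g$ be a real function with four continuous derivatives on $[a,b]\subset[Y,2Y]$. Suppose that $-g''\asymp FY^{-2}$, and that $g^{(j)}\ll FY^{-j}$ for $j=3,4$. Then, with $y_k$ defined by $g'(y_k)=k$,
\begin{equation}\label{eq:vdc}
\sum_{a<n\le b}e(g(n))=\sum_{g'(b)\le k\le g'(a)}\frac{e(g(y_k)-ky_k-\frac18)}{|g''(y_k)|^{1/2}}+O\Big(\frac Y{\sqrt F}+\log\Big(2+\frac FY\Big)\Big).
\end{equation}
Terms at the endpoints of either sum may be absorbed in the error.

\begin{proposition}\label{prop:U}
We have $\mathcal U(N,N_1)\ll N^2(\log N)^3$.
\end{proposition}

\begin{proof}
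For each $x$ substitute $u=\ell(x)-\tau/W^2$. This expresses $\mathcal U(N,N_1)$ as an average over $\tau$, with weight $\psi(\tau)$, of the sum of $e(f(x))$ over those $x$ with $N<\lambda(x)\le N_1$ and $\max c_ix_i>N\min c_ix_i$. Here $c_i=\exp(-\tau_i/W^2)\asymp1$. For almost all $\tau$ the three numbers $c_ix_i$ are distinct for every $x$. By symmetry, it is enough to bound the sum over the integer points of the region $\mathcal R$ defined by
$$
N<\lambda(x)\le N_1,\qquad c_1x_1<c_2x_2<c_3x_3,\qquad c_3x_3>Nc_1x_1.
$$

Fix $x_1$ and $x_2$, and put $r=x_1x_2$. Since $x_3\gg N$ we have $r\ll N^2$. The variable $x_3$ runs over an interval, and we apply \eqref{eq:vdc} with $g(y)=\frac32(ry)^{2/3}$, $Y=N^3/r$ and $F=N^2$. We find that
$$
y_k=\frac{r^2}{k^3},\qquad g(y_k)-ky_k=\frac{r^2}{2k^2},\qquad |g''(y_k)|^{-1/2}=\frac{\sqrt3\,r}{k^2}.
$$
The error terms contribute
$$
\ll\sum_{x_1x_2\ll N^2}\Big(\frac{N^2}{x_1x_2}+\log N\Big)\ll N^2(\log N)^2,
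$$
and the main terms give a constant multiple of
\begin{equation}\label{eq:dual}
\sum_{\substack{x_1,x_2,k\ge1\\ (x_1,\,x_2,\,x_1^2x_2^2/k^3)\in\mathcal R}}\frac{x_1x_2}{k^2}\,e\Big(\frac{x_1^2x_2^2}{2k^2}\Big).
\end{equation}

At the point $(x_1,x_2,y_k)$ we have $\lambda=x_1x_2/k$ and $y_k=\lambda^2/k$. So in \eqref{eq:dual} the weight is $\asymp N/k$, and the condition $y_k\gg Nx_1$ forces $x_1k\ll N$. For fixed $x_1$ and $k$, the conditions defining $\mathcal R$ confine $x_2$ to an interval of length $\ll Nk/x_1$.

For $(a,q)=1$, completing the sum shows that the sum of $e(an^2/q)$ over an interval of length $H$ is $\ll Hq^{-1/2}+q^{1/2}\log2q$. The fraction $x_1^2/2k^2$ has reduced denominator $q\asymp k^2/(k,x_1)^2$. By partial summation in $x_2$, the sum \eqref{eq:dual} is therefore
$$
\ll\sum_{x_1k\ll N}\frac Nk\Big(\frac{N(k,x_1)}{x_1}+k\log N\Big)\ll N^2(\log N)^3,
$$
as required.
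\end{proof}

\section{Estimating $\mathcal B(N,N_1)$: Passing to theta sums}

\noindent We now use the homogeneity of $f$ to bound the sum over each tube in terms of one of the lattices of \S3.

\begin{proposition}\label{prop:B}
We have
$$
\mathcal B(N,N_1)\ll N^{2+\epsilon}+N^{13/6}(\log N)\int_{\mathcal H}\vt(\Lam(u,W))^{1/2}\,du.
$$
\end{proposition}

\begin{proof}
Given $u\in\Pi$, let $d$ be the diagonal matrix with entries $e^{u_i}$. Put $y=d^{-1}x$ and $\mu=(y_1+y_2+y_3)/3$. Then $\lambda(y)=\lambda(x)$, $f(y)=f(x)$ and $\ell(y)=\ell(x)-u$. For the terms of $\mathcal T(u)$ we have $|\ell(y)|\le W^{-2}$. Since the coordinates of $\ell(y)$ add up to zero, it follows that
$$
\mu=\lambda(x)(1+O(W^{-4}))=\lambda(x)+O(1).
$$

We first remove the sharp cut-off. Let $\eta$ be the trapezoidal function which equals $1$ on $[N,N_1]$ and vanishes outside $[N-1,N_1+1]$. Replacing the condition $N<\lambda(x)\le N_1$ by the weight $\eta(\mu)$ only affects terms for which $x_1x_2x_3$ is within $O(N^2)$ of $N^3$ or of $N_1^3$. By \eqref{eq:unity} and the divisor bound, this changes $\mathcal B(N,N_1)$ by $O(N^{2+\epsilon})$.

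Fix a smooth function $\eta_0$ supported in $[\frac14,4]$ and equal to $1$ on $[\frac12,2]$, so that $\eta(\mu)=\eta(\mu)\eta_0(\mu/N)$. The Fourier transform of $\eta$ has $L^1$ norm $O(\log N)$, and $\mu$ is linear in $x$. Since $W^4\cdot W^{5/2}=N^{13/6}$, it now suffices to show that, uniformly for $b\in\R^3$,
\begin{equation}\label{eq:goal}
\Theta:=\sum_{x\in\mathbb N^3}\eta_0\Big(\frac\mu N\Big)\psi(W^2\ell(y))\,e(f(y)+b\cdot x)\ll W^{5/2}\vt(\Lam(u,W))^{1/2}.
\end{equation}

Consider the quadratic form $q(y)=\frac12(|Py|^2-|Qy|^2)$. For small $v\in\Pi$ we have
$$
f(\one+v)=\tfrac32\big(1-\tfrac12|v|^2+v_1v_2v_3\big)^{2/3}=q(\one+v)+E(v),
$$
where $E$ is analytic and $E(v)\ll|v|^3$. Write $y=(W^3P+WQ)z$, where $z=r\one+z'$ with $r\in\R$ and $z'\in\Pi$. Then $\mu=Nr$ and $y=rW^3(\one+z'/(rW^2))$. Both $f$ and $q$ are homogeneous of degree two, and so
\begin{equation}\label{eq:rescale}
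f(y)-q(y)=r^2W^6E\Big(\frac{z'}{rW^2}\Big),\qquad W^2\ell(y)=W^2\ell\Big(\one+\frac{z'}{rW^2}\Big).
\end{equation}
Define
$$
\Phi(z)=\eta_0(r)\,\psi(W^2\ell(y))\,e(f(y)-q(y))
$$
when $y\in\R_{>0}^3$, and $\Phi(z)=0$ otherwise. On the support of $\Phi$ we have $r\asymp1$ and $y/\mu=\one+O(W^{-2})$, so that $z'\ll1$. The functions $E(v)$ and $\ell(\one+v)$ vanish at $v=0$ to orders three and one respectively. Hence \eqref{eq:rescale} shows that $\Phi$ is smooth, with derivatives of each order bounded independently of $W$ and $u$.

Put $A=d(W^3P+WQ)$ and $B=d^{-1}(P-Q)d^{-1}$. Then $\det A=W^5$, and
$$
\Theta=\sum_{x\in\Z^3}\Phi(A^{-1}x)\,e(\tfrac12x\cdot Bx+b\cdot x).
$$
We expand $|\Theta|^2$, write the two variables as $x+h$ and $x$, and apply Poisson summation in $x$. This gives
\begin{align*}
|\Theta|^2&\le W^5\sum_{h,k\in\Z^3}\Big|\int_{\R^3}\Phi(z+A^{-1}h)\overline{\Phi(z)}\,e\big(z\cdot A^{\mathsf T}(Bh-k)\big)\,dz\Big|\\
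&\ll W^5\sum_{h,k\in\Z^3}\big(1+|A^{-1}h|+|A^{\mathsf T}(Bh-k)|\big)^{-7},
\end{align*}
by the bounded support of $\Phi$ and integration by parts. In the notation \eqref{eq:pm} we have
$$
A^{-1}h=\tfrac1{\sqrt2}(W^{-3}P+W^{-1}Q)(p+m),\qquad A^{\mathsf T}(Bh-k)=\sqrt2\,(W^3Pm-WQp).
$$
By \eqref{eq:norm}, the sum of the lengths of these two vectors is $\gg|a_W(p,m)|$. Now \eqref{eq:equiv} gives $|\Theta|^2\ll W^5\vt(\Lam(u,W))$, which is \eqref{eq:goal}.
\end{proof}

It remains to show that $\vt(\Lam(u,W))^{1/2}$ is $O(N^\epsilon)$ on average. In \S\S7--8 we show that its average scarcely grows as the parameter $w$ increases. In \S9 we find a value $w_0\le W$ at which the average can be estimated directly.

\section{An average over unipotent matrices}

\noindent For $u\in\Pi$ define a linear map on $V$ by
$$
D_u(p,m)=-(u\circ m,\ u\circ p),
$$
where $\circ$ denotes the coordinatewise product. These maps commute, and differentiating \eqref{eq:pm} shows that
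\begin{equation}\label{eq:orbit}
\Lam(u,w)=a_w\exp(D_u)\Lam(0,1).
\end{equation}
Since $u\circ\one=u\in\Pi$, the map $D_u$ sends each $V_j$ into $V_{j+2}\oplus V_{j-2}$, where $V_{\pm5}=\{0\}$. We write $D_u=D_u^++D_u^-$ accordingly, so that
\begin{equation}\label{eq:conj}
a_wD_u^\pm a_w^{-1}=w^{\pm2}D_u^\pm.
\end{equation}
Taking the part of $[D_u,D_{u'}]=0$ which raises weights by four, we see that the maps $D_u^+$ also commute.

Let $\sigma=(2,-1,-1)$ and $\sigma'=(0,1,-1)$. These form a basis of $\Pi$, and $\sigma\circ\sigma=\sigma+2\cdot\one$ and $\sigma\circ\sigma'=-\sigma'$. Up to non-zero constant factors, $D_\sigma^+$ therefore acts by
$$
(\one,0)\mapsto(0,\sigma)\mapsto(\sigma,0)\mapsto(0,\one)\mapsto0,\qquad(0,\sigma')\mapsto(\sigma',0)\mapsto0.
$$
The weights in these two strings are $-3,-1,1,3$ and $-1,1$. Thus $V$ is a representation of $\mathfrak{sl}_2(\R)$, with the given weights and with $D_\sigma^+$ as the raising operator. The same then holds for each exterior power $\bigwedge^iV$. Consequently $\bigwedge^iV$ has a basis made up of strings
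\begin{equation}\label{eq:string}
b_{-n}\mapsto b_{-n+2}\mapsto\cdots\mapsto b_n\mapsto0
\end{equation}
under $D_\sigma^+$, where $b_j$ has weight $j$. The weights in $\bigwedge^iV$ lie in $[-4,4]$ when $i\ne3$. When $i=3$ they are odd and lie in $[-5,5]$.

\begin{lemma}\label{lem:average}
For $K\ge1$, $0\le i\le6$ and every non-zero $v\in\bigwedge^iV$, we have
$$
\int_{\substack{\tau\in\Pi\\ |\tau|\le1}}|a_K\exp(D_\tau^+)v|^{-1/2}\,d\tau\ll|v|^{-1/2},
$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
We may suppose that $|v|=1$, so that $|\exp(D_\tau^+)v|\asymp1$ throughout the disc. Let $\mathcal E(\delta)$ be the set of $\tau$ in the disc with $|a_K\exp(D_\tau^+)v|\le\delta$. It is enough to bound $\sum_\delta\delta^{-1/2}\,\mathrm{meas}\,\mathcal E(\delta)$, where $\delta$ runs over the powers of two below a small absolute constant.

Consider a line $\tau=\tau'+r\sigma$, with $\tau'$ in the disc and orthogonal to $\sigma$. The vector $v'=\exp(D_{\tau'}^+)v$ has a coordinate of size $\gg1$ in one of the strings \eqref{eq:string}. The coefficient of the top vector $b_n$ of that string in $\exp(rD_\sigma^+)v'$ is then a polynomial $G(r)$, of degree at most $n$, with a coefficient of size $\gg1$. Moreover
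$$
|a_K\exp(D_\tau^+)v|\gg K^n|G(r)|.
$$
If $n=0$, the line does not meet $\mathcal E(\delta)$. If $n\ge1$, Lagrange interpolation shows that the set of $r\in[-1,1]$ with $G(r)\ll\delta K^{-n}$ has measure $\ll\delta^{1/n}K^{-1}$. Thus every line parallel to $\sigma$ meets $\mathcal E(\delta)$ in a set of measure
\begin{equation}\label{eq:lines}
\ll\delta^{1/4}K^{-1}\quad\text{if }i\ne3,\qquad\qquad\ll\delta^{1/5}K^{-1}\quad\text{if }i=3.
\end{equation}

If $i\ne3$, then $\mathcal E(\delta)$ is empty unless $\delta\gg K^{-4}$. Our sum is then
$$
\ll K^{-1}\sum_{\delta\gg K^{-4}}\delta^{-1/4}\ll1.
$$

When $i=3$ we must also use the second dimension of $\Pi$. We claim that $\mathcal E(\delta)$ has diameter $\ll\delta K^3$. In proving this we may assume that $\delta K^3$ is small and that $\mathcal E(\delta)$ is not empty. Write $v_j$ for the component of $v$ of weight $j$. For $\tau\in\mathcal E(\delta)$, every component of $\exp(D_\tau^+)v$ of weight at least $-3$ has length at most $\delta K^3$. The only other component is $v_{-5}$, and so
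\begin{equation}\label{eq:low}
|v_{-5}|\gg1,\qquad|v_{-3}+D_\tau^+v_{-5}|\le\delta K^3.
\end{equation}

The vectors of weight $-5$ form the line $V_{-3}\wedge V_{-1}\wedge V_{-1}$. This line is annihilated by $D_\tau^+$ only if $D_\tau^+$ vanishes on $V_{-1}$, which means that $\tau\circ m\in\R\one$ for all $m\in\Pi$. Taking $m=(1,-1,0)$ then gives $\tau_1=\tau_2=0$, and so $\tau=0$. Hence $|D_\tau^+v_{-5}|\gg|\tau|$ for all $\tau\in\Pi$, and the claim follows from \eqref{eq:low}.

By the claim and \eqref{eq:lines}, our sum in the case $i=3$ is
$$
\ll K^{-1}\sum_\delta\delta^{-3/10}\min(1,\delta K^3)\ll K^{-1/10}.
$$
This proves the Lemma.
\end{proof}

\section{Lowering the parameter $w$}

\noindent Lemma \ref{lem:average} controls the covolume of one sublattice, whereas \eqref{eq:equiv} involves a maximum over all sublattices. Following the idea of Eskin, Margulis and Mozes \cite{EMM}, we use \eqref{eq:submod} to show that only boundedly many sublattices matter at each step.

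\begin{proposition}\label{prop:descent}
For $u^0\in\Pi$ and $1\le w_0\le W$ we have
$$
\int_{|u-u^0|\le1}\vt(\Lam(u,W))^{1/2}\,du\ll_\epsilon W^\epsilon\int_{|u-u^0|\le2}\vt(\Lam(u,w_0))^{1/2}\,du.
$$
\end{proposition}

\begin{proof}
Let $K$ be a large constant, to be chosen in terms of $\epsilon$. For a lattice $L$ of rank $i$, and for a lattice $\Lam$ of rank six, put
$$
\phi(L)=K^{-7i(6-i)}\cov(L)^{-1/2},\qquad\beta(\Lam)=\max_{L\subset\Lam}\phi(L).
$$
The maximum is attained at a primitive sublattice, and $\beta(\Lam)\asymp_K\vt(\Lam)^{1/2}$ by \eqref{eq:equiv}.

Call a primitive sublattice $L\subset\Lam$ \emph{leading} if $\phi(L)\ge K^{-6}\beta(\Lam)$. Suppose that $L$ and $L'$ are distinct primitive sublattices of the same rank $i$. Then $L\cap L'$ and $L+L'$ have ranks $i-j$ and $i+j$ for some $j\ge1$, and \eqref{eq:submod} gives
$$
\phi(L)\phi(L')\le K^{-14j^2}\phi(L\cap L')\phi(L+L')\le K^{-14}\beta(\Lam)^2.
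$$
So $L$ and $L'$ are not both leading. Hence $\Lam$ has at most seven leading sublattices.

Now let $w\ge K^2$ and $|\tau|\le1$, and put $\Lam=\Lam(u,w)$. By \eqref{eq:orbit} and \eqref{eq:conj} we have $\Lam(u+\tau/w^2,Kw)=g_\tau\Lam$, where
$$
g_\tau=a_K\exp(D_\tau^++w^{-4}D_\tau^-)=\big(I+O(K^6w^{-4})\big)\,a_K\exp(D_\tau^+).
$$
The first factor on the right is $I+O(K^{-2})$. Thus Lemma \ref{lem:average}, applied to the wedge product of a basis of $L$, gives
$$
\int_{|\tau|\le1}\phi(g_\tau L)\,d\tau\ll\phi(L)
$$
with an absolute constant. Also $g_\tau$ changes any covolume by a factor at most $O(K^5)$, and so changes $\phi$ by a factor at most $K^3$ when $K$ is large. It follows that the maximum defining $\beta(g_\tau\Lam)$ is attained at $g_\tau L$ for some leading $L\subset\Lam$. Summing over the leading sublattices, we obtain
\begin{equation}\label{eq:step}
\frac1\pi\int_{|\tau|\le1}\beta\big(\Lam(u+\tau/w^2,Kw)\big)\,d\tau\le C\beta(\Lam(u,w)),
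\end{equation}
where $C>1$ is an absolute constant. In particular $C$ does not depend on $K$.

Integrating \eqref{eq:step} over $|u-u^0|\le R+w^{-2}$ gives, for any $R>0$,
$$
\int_{|u-u^0|\le R}\beta(\Lam(u,Kw))\,du\le C\int_{|u-u^0|\le R+w^{-2}}\beta(\Lam(u,w))\,du.
$$
Starting from $R=1$, we use this with $w=W/K,\ W/K^2,\ldots$ for as long as $w\ge K^2w_0$. There are at most $\log W/\log K$ steps, and possibly none. The radius stays below $2$, since the increments form a geometric progression with sum $O(K^{-4})$. At the end the parameter lies between $w_0$ and $K^3w_0$, and replacing it by $w_0$ changes $\beta$ by a factor $O_K(1)$. The total loss is $O_K(W^{\log C/\log K})$, and we choose $K$ so large that $\log C/\log K\le\epsilon$.
\end{proof}

\section{The lattices $\Lam(u,w_0)$}

\noindent When $u^0$ is bounded we can simply take $w_0=1$ in Proposition \ref{prop:descent}. For large $u^0$ the lattice $\Lam(u,1)$ has very short coordinate vectors. We then choose $w_0$ so that a sublattice spanned by such vectors has covolume about $1$.

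\begin{proposition}\label{prop:start}
For every $u^0\in\mathcal H$ there is a number $w_0\in[1,W]$ such that
$$
\int_{|u-u^0|\le2}\vt(\Lam(u,w_0))^{1/2}\,du\ll\log N.
$$
\end{proposition}

\begin{proof}
The isometry class of $\Lam(u,w)$ is unchanged if we permute the coordinates of $u$. It is also unchanged if we replace $u$ by $-u$, as one sees by exchanging $h$ and $k$. So we may assume that $u_2^0\le u_3^0\le0\le u_1^0$. Put $U_i=\exp|u_i^0|$. Then
\begin{equation}\label{eq:U}
U_2\ge U_3\ge1,\qquad U_1=U_2U_3,\qquad U_1U_2\le N,
\end{equation}
and in particular $U_1\le N^{2/3}$. We take
$$
w=w_0=\max\big(U_1^{2/5},\,(U_1U_2)^{1/4}\big)\le N^{4/15}\le W.
$$
By \eqref{eq:U}, the maximum equals its first entry exactly when $U_3\ge U_1^{2/5}$.

As coordinates on the disc $|u-u^0|\le2$ we use
$$
\xi=e^{-u_3}\in[e^{-2}U_3,e^2U_3],\qquad\xi'=e^{-u_2}\in[e^{-2}U_2,e^2U_2].
$$
Both intervals have length at least $1$, and $du$ is bounded by a constant multiple of the uniform probability measure on their product.

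Consider a lattice vector with $k_1=h_2=h_3=0$, and put $c=(h_1e^{-u_1},k_2e^{u_2},k_3e^{u_3})$. Then $\sqrt2\,p=c$ and $\sqrt2\,m=(c_1,-c_2,-c_3)$. Since $c_1-c_2-c_3$ does not vanish at $c=\one$, we have $|c|\ll|Qc|+|c_1-c_2-c_3|$. Hence by \eqref{eq:norm} the length of the vector is $\asymp w^3|c_1-c_2-c_3|+w|c_2|+w|c_3|$, that is,
\begin{equation}\label{eq:length}
\asymp\frac{w^3}{U_1}|h_1-k_2\xi-k_3\xi'|+\frac w{U_2}|k_2|+\frac w{U_3}|k_3|.
\end{equation}

\emph{Case 1: $U_3\ge U_1^{2/5}$.} Here $w=U_1^{2/5}\le U_3\le U_2$. Let $L$ be the sublattice $k_1=h_2=h_3=0$. Then $L^\omega=L$, and $\cov(L)\asymp w^5/(U_1U_2U_3)=1$ by \eqref{eq:length}. Put $\delta=U_1/w^3=w^{-1/2}\le1$. Lemma \ref{lem:sympl} and \eqref{eq:equiv} give
$$
\vt(\Lam(u,w))^{1/2}\ll\#\Big\{(h_1,k_2,k_3):\ |k_2|\le\frac{U_2}w,\ |k_3|\le\frac{U_3}w,\ |h_1-k_2\xi-k_3\xi'|\le\delta\Big\}.
$$
The triples with $k_2=k_3=0$ contribute $O(1)$. For any other pair $(k_2,k_3)$, the number of admissible $h_1$ has mean value $O(\delta)$ over $\xi$ and $\xi'$. The integral is therefore $\ll1+\delta U_2U_3/w^2\ll1$.

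\emph{Case 2: $U_3<U_1^{2/5}$.} Here $w=(U_1U_2)^{1/4}$, and \eqref{eq:U} gives $U_3\le w\le U_2$. For $Y\ge1$ and real $\alpha$ put
$$
\nu(\alpha,Y)=\#\{(a,b)\in\Z^2:\ |a-b\alpha|\le1/Y,\ |b|\le Y\}.
$$
This function is at least $1$ and has period $1$ in $\alpha$. We claim that
\begin{equation}\label{eq:nu}
\int_0^1\nu(\alpha,Y)^2\,d\alpha\ll\log2Y.
\end{equation}
Indeed, $\nu(\alpha,Y)\ll1+1/\rho$ by \eqref{eq:equiv}, where $\rho\ge1/Y$ is the length of a shortest non-zero vector in the unimodular lattice $\{(Y(a-b\alpha),b/Y)\}$. If $\rho\le\delta<1$, then $b\alpha$ is within $\delta/Y$ of an integer for some $1\le b\le\delta Y$. This happens on a set of $\alpha\in[0,1]$ of measure $O(\delta^2)$, and summing over dyadic $\delta$ gives \eqref{eq:nu}.

Let $L$ be the sublattice on which only $h_1$ and $k_2$ may be non-zero. Since $w^3/U_1=U_2/w$, taking $k_3=0$ in \eqref{eq:length} shows that
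$$
\cov(L)\asymp1,\qquad\vt(L)\ll\nu(\xi,U_2/w).
$$

The lattice $L^\omega$ is given by $k_1=h_2=0$, so $(h_3,k_3)$ are coordinates on $L^\omega/L$. Any vector $v=a_w(p,m)$ in the real span of $L^\omega$ has $m_1=p_1$ and $m_2=-p_2$. By \eqref{eq:norm} it follows that
\begin{align*}
m_3&=(m_1+m_2+m_3)-(p_1-p_2)\ll|v|/w,\\
p_3&=(p_3-p_1)+m_1\ll w|v|.
\end{align*}
By \eqref{eq:pm} we have $\sqrt2\,m_3=(h_3\xi^2-k_3)/\xi$ and $p_3+m_3=\sqrt2\,h_3\xi$. Therefore the vector of $L^\omega/L$ with coordinates $(h_3,k_3)$ has length
$$
\gg\frac w{U_3}|k_3-h_3\xi^2|+\frac{U_3}w|h_3|,
$$
and so $\vt(L^\omega/L)\ll\nu(\xi^2,w/U_3)$. Lemma \ref{lem:sympl} now gives
$$
\vt(\Lam(u,w))^{1/2}\ll\nu(\xi,U_2/w)\,\nu(\xi^2,w/U_3)^{1/2}\le\nu(\xi,U_2/w)^2+\nu(\xi^2,w/U_3)^2.
$$
We integrate the two terms on the right in the variables $\xi$ and $\xi^2$ respectively. Each variable ranges over an interval of length at least $1$, with density bounded by a constant multiple of the uniform one. By periodicity and \eqref{eq:nu}, the integral is $O(\log N)$.
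\end{proof}

\section{Conclusion of the proof of Theorem 1}

\noindent In \eqref{eq:split} we divided $\mathcal S(N,N_1)$ into an unbalanced part and a balanced part. The unbalanced part is $O(N^2(\log N)^3)$ by Proposition \ref{prop:U}.

For the balanced part, cover $\mathcal H$ by $O((\log N)^2)$ unit discs with centres in $\mathcal H$. On each disc we apply Proposition \ref{prop:descent}, with the value of $w_0$ supplied by Proposition \ref{prop:start}. This gives
$$
\int_{\mathcal H}\vt(\Lam(u,W))^{1/2}\,du\ll N^\epsilon,
$$
and then Proposition \ref{prop:B} gives $\mathcal B(N,N_1)\ll N^{13/6+\epsilon}$.

Writing $X=N^3$, we have shown that $S(X_1)-S(X)\ll X^{13/18+\epsilon}$ whenever $X$ is large and $X<X_1\le2X$. Theorem 1 follows on adding these bounds over dyadic intervals.

\end{document}
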